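\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}

\title{The limit law for the longest cycle in a sparse random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $L$ be the length of the longest cycle in an Erd\H os--R\'enyi random graph with $n$ vertices and constant average degree $c$. Anastos, Erde, Kang and Pfenninger proved a central limit theorem for $L$ when $c\ge20$. We determine the limit law of $L$ for every $c>1$. For an explicit constant $f(c)$, the quantity $(L-f(c)n)/\sqrt n$ converges in distribution to the minimum of finitely many centred, jointly Gaussian variables, indexed by the minimisers of a variational problem. We show that the minimiser is unique, so that the limit is Gaussian, when $c\ge6$ and when $c$ is close to $1$.

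We also prove that for every $c>1$ the longest cycle is within $n^{1/2-\eps}$ of the largest 2-regular subgraph.
\end{abstract}
\maketitle

\section{Introduction}

Write $L(G)$ for the length of the longest cycle in a graph $G$. In 1981, settling a conjecture of Erd\H os, Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} proved that if $c>1$ is constant and $G\sim\G(n,c/n)$, then $L(G)=\Omega(n)$ with high probability. In the same year Karp and Sipser~\cite{KS} found the asymptotic matching number of $G$. The fluctuations of the matching number are now understood: Glasgow, Kwan, Sah and Sawhney~\cite{GKSS}, completing work of Pittel and of Krea\v ci\'c, proved that they are Gaussian for every $c$.

For the longest cycle, the corresponding results require large average degree. The first part of the next theorem is due to Anastos and Frieze~\cite{AF} for sufficiently large $c$, and to Anastos~\cite{Ana} in the stated range. The second part is due to Anastos, Erde, Kang and Pfenninger~\cite{AEKP}.

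\begin{theorem}\label{thm:known}
Fix $c\ge20$ and let $G\sim\G(n,c/n)$. Then $L(G)/n$ converges in probability to a constant, and $(L(G)-\E L(G))/\sqrt{\operatorname{Var}L(G)}\overset d\to\mathcal N(0,1)$.
\end{theorem}

The proofs split $G$ into a robustly Hamiltonian core and many small pieces, a decomposition that is not available for small $c$. In addition, the central limit theorems in \cite{GKSS,AEKP} are non-constructive: they do not locate the mean to within the size of the fluctuations.

Our main result gives the limit law for every $c>1$, with an explicit centring. To state it, consider a finite list $x$ of elements of $[-\infty,\infty]$. Let $x_{(1)}\ge x_{(2)}$ be its two largest entries (padding with $-\infty$ if necessary), and put
\[
\phi(x)=\min(1+x_{(1)},-x_{(2)}),\qquad D(x)=(1+x_{(1)}+x_{(2)})_+ .
\]

\begin{definition}\label{def:solution}
Fix $c>1$. Let $\mu\ne\delta_{-\infty}$ be a probability law on $[-\infty,\infty)$, and let $x$ be a list of $\operatorname{Poisson}(c)$ many independent samples from $\mu$. We call $\mu$ a \emph{solution} if $\phi(x)$ has law $\mu$. In this case, with $y,y'\sim\mu$ independent, let
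\[
B(\mu)=\E D(x)-\frac c2\E(y+y')_+ .
\]
Let $f(c)$ be the infimum of $B$ over all solutions. A \emph{minimiser} is a solution attaining this infimum, and it is \emph{half-integral} if it is supported on $\frac12\Z\cup\{-\infty\}$.
\end{definition}

The map $\phi$ is a zero-temperature form of the cavity equations which Marinari and Semerjian~\cite{MS} introduced in a non-rigorous study of long cycles.

\begin{theorem}\label{thm:main}
Fix $c>1$ and let $G\sim\G(n,c/n)$. The number $k=k(c)$ of half-integral minimisers is finite and nonzero, and
\[
\frac{L(G)-f(c)n}{\sqrt n}\overset d\to\min(Z_1,\dots,Z_k),
\]
where $(Z_1,\dots,Z_k)$ is a centred Gaussian vector whose entries have positive variance. Its covariance matrix is given in \eqref{eq:cov}.
\end{theorem}

\begin{theorem}\label{thm:CLT}
There is $c_0>1$ such that $k(c)=1$ whenever $1<c<c_0$ or $c\ge6$. For such $c$ we therefore have $(L(G)-f(c)n)/\sqrt n\overset d\to\mathcal N(0,\sigma_c^2)$ with $\sigma_c>0$.
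\end{theorem}

\begin{remark}
We expect that $k(c)=1$ for all $c>1$, but we have not proved this for $c_0\le c<6$. What remains is a deterministic question about one explicit map of the plane; see Section~\ref{sec:half}. Theorem~\ref{thm:main} does not depend on its answer.
\end{remark}

\subsection{The largest 2-regular subgraph}
Let $L_2(G)\ge L(G)$ be the largest number of vertices in a 2-regular subgraph of $G$. Computing $L$ is NP-hard, whereas computing $L_2$ is a weighted matching problem. One half of our proof shows that their difference is polynomially smaller than their fluctuations.

\begin{theorem}\label{thm:2reg}
For every $c>1$ there is $\eps>0$ such that $G\sim\G(n,c/n)$ satisfies $L_2(G)-L(G)\le n^{1/2-\eps}$ with high probability. In particular, Theorems~\ref{thm:main} and~\ref{thm:CLT} also hold for $L_2$.
\end{theorem}

\subsection{Notation}
We fix $c>1$ and write $f=f(c)$. All constants may depend on $c$, and ``whp'' means with probability $1-o(1)$. Let $\beta>0$ solve $\beta=c(1-e^{-\beta})$, and put
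\[
c_*=ce^{-\beta}<1,\qquad\psi(a)=c(1+a)e^{-a},\qquad\lambda=\lceil\log n\rceil^{200}.
\]
We write $T$ for a Galton--Watson tree with $\operatorname{Poisson}(c)$ offspring, and $W_1$ for the Wasserstein distance. Weak limits of laws are taken on the compact space $[-\infty,\infty]$.

\section{Proof ideas}

\subsection{Ports}
We relax the problem by allowing any number of cycles, and by allowing paths to end at \emph{ports}, each of which has a price. Penalised relaxations of this kind were used for matchings by W\"astlund~\cite{Was}. Forcing a path to end at a given vertex changes the optimum along a single trail, so it affects at most one other port. Hence a few random ports, too few to matter at scale $\sqrt n$, make random vertices almost non-interacting. This plays the role of the pinning lemma of \cite{CKPZ}, and it yields the recursion in Definition~\ref{def:solution} with a polynomial error.

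\subsection{Fluctuations and centring}
As in Aldous's work on the assignment problem~\cite{Ald}, the recursion provides certificates of optimality. Averaging two certificates shows that every minimiser is endogenous in the sense of \cite{AB}, meaning that it is a function of the tree. If the minimiser is unique, the effect of adding an edge is then approximately local, and this gives Gaussian fluctuations (compare \cite{AEKP}). In general we use further ports to select each minimiser in turn. The resulting minimum of Gaussians resembles the limit law for stochastic programs with several optimisers~\cite{Sha}.

To find the centring, we show that the optimum is almost equal to the sum of its vertex increments minus the sum of its edge increments. This is a pathwise relative of the scheme in \cite{ASS}. It implies that the mean per vertex hardly changes as the number of vertices grows from $n$ to $e^{n^2}$, where a crude estimate is accurate enough.

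\subsection{Obtaining a single cycle}
Switching two edges can merge two cycles of an optimal configuration, but may destroy its optimality. We restore optimality by subdividing the two new edges with isolated vertices, which costs only a small power of $n$ in probability. This shows that there are at most $n^{1/2-\eps}$ cycles. We then join them using sprinkling and a version of P\'osa's rotations~\cite{Pos} in which vertices may be discarded.

\section{Scaffold of the proof}

In this section we define the relaxation and deduce Theorems~\ref{thm:main} and~\ref{thm:2reg} from a sequence of lemmas.

\subsection{The relaxed problem}

\begin{definition}
An \emph{instance} $I$ is a finite graph together with a finite set of \emph{ports}. Each port sits at a vertex and has a \emph{price} in $[-\lambda,\lambda]$. Every vertex has two \emph{default} ports of price $-\lambda$. The \emph{items} at a vertex are its edges and ports. A \emph{configuration} is a set of edges and ports containing zero or two items at each vertex. Its \emph{value} is the number of vertices it covers plus the total price of its ports. Let $F(I)$ be the maximum value, and write $F_0(G)$ when the graph is $G$ and all ports are default.
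\end{definition}

Clearly $L\le L_2\le F_0$, so Theorem~\ref{thm:2reg} follows from the next lemma, proved in Section~\ref{sec:cycle}.

\begin{lemma}\label{lem:relax}
There is $\eps>0$ such that $G\sim\G(n,c/n)$ whp satisfies $F_0(G)-L(G)\le n^{1/2-\eps}$.
\end{lemma}

To \emph{force} a set $S$ of vertices is to add a port of price zero at each of them and to insist that these ports be used. Write $F(I;S)$ for the resulting optimum, and define
\[
V_I(S)=F(I;S)-F(I),\qquad m_a^S=V_I(S\cup\{a\})-V_I(S),\qquad m_a=m_a^\emptyset .
\]
We omit braces, writing for example $V_I(ab)$. Using one default port to repair a configuration shows that $|m_a^S|\le\lambda$. Adding a port of price $t$ at $a$ increases $F$ by $(t+m_a)_+$, and adding an edge $ab$ increases it by $V_I(ab)_+$. Let $\mu_I$ be the empirical law of the numbers $m_a$.

If $v$ is the root of a tree, then $m_v=\phi(x)$, and deleting $v$ decreases $F$ by $D(x)$. Here $x$ lists the prices at $v$ and the values $m_u$ of the children $u$, computed in their own subtrees.

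Given two configurations $H,H'$, pair up the items of $H\triangle H'$ at each vertex. If there are four such items, pair each item of $H$ with an item of $H'$. This splits $H\triangle H'$ into \emph{trails}, each of which is closed or has two ports as its ends. Checking one vertex at a time gives the following \emph{exchange property}: any set of trails can be toggled in $H$, the resulting changes in value are additive, and toggling a trail in $H'$ has the opposite effect to toggling it in $H$.

Our non-default ports will always have conditionally independent, continuously distributed prices; we call them \emph{random ports}. Almost surely, all optimal configurations use the same random ports. By \emph{ports of density $\theta$ on $W$} we mean an independent Poisson process of ports with intensity $\theta$ per vertex and per unit of price in the interval $W$.

\begin{lemma}\label{lem:probe}
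Forcing one more vertex, or adding one more port, changes the status (used or unused) of at most one other random port. If $I$ includes ports of density $\theta$ on $W$, then for fixed $S$ and $b\notin S$,
\[
\sum_{a\notin S\cup\{b\}}\E\operatorname{Leb}\bigl\{t\in W:-t\text{ lies between }m_a^S\text{ and }m_a^{S\cup\{b\}}\bigr\}\le1/\theta .
\]
\end{lemma}
\begin{proof}
Take optimal configurations before and after the change, and toggle in both the trail containing the new port (if there is one). The sum of their values is unchanged, so both results are optimal. The trail has only one other end, which proves the first claim. By the Mecke formula, $\theta$ times the displayed sum is at most the expected number of ports that change status when $b$ is forced.
\end{proof}

\subsection{Local structure}

\begin{definition}
A random instance is \emph{admissible} if its graph is $\G(N,p)$, with $N\ge n/2$ and $|Np-c|\le2cN^{-1/3}$, and its random ports are as follows.
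\begin{itemize}
\item There are \emph{base ports}, of density $\theta_0=n^{-3/4}$ on $[-\lambda,\lambda]$.
\item There is an independent Poisson process of \emph{sites} $(v,s)$, with $s$ uniform in $[0,1]$ and intensity at most $n^{-1/3}$ per vertex $v$. Each site produces at most one port at $v$, by a fixed rule that depends on $s$ and on the ball of radius $\sqrt{\log n}$ about $v$.
\end{itemize}
\end{definition}

Our estimates are uniform over admissible instances. In particular, $N$ may be much larger than $n$. The next three lemmas are proved in Sections~\ref{sec:cavity} and~\ref{sec:half}.

\begin{lemma}\label{lem:tail}
There are $C,\gamma,\delta>0$ such that a uniformly random vertex $v$ of an admissible instance satisfies $\E(m_v-t)_+\le Ce^{-\gamma t}+n^{-\delta}$ for all $t\ge0$. In particular, all moments of $(m_v)_+$ are bounded.
\end{lemma}

\begin{lemma}\label{lem:structure}
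There are finitely many half-integral minimisers $\mu_1,\dots,\mu_k$, with $k\ge1$. There is a function $\mathbf m(T)=(m^1(T),\dots,m^k(T))$ such that $m^j(T)\sim\mu_j$, and $m^j(T)$ is obtained by applying $\phi$ to the values of $m^j$ on the subtrees of the children of the root. All entries are $-\infty$ if $T$ is finite, and otherwise all are real. The set $\mathcal S\subseteq(\frac12\Z)^k$ of real atoms of $\mathbf m(T)$ is totally ordered coordinatewise, and is invariant under $\tau\mapsto\tau\pm1$ and $\tau\mapsto-\tau$. Each $\tau\in\mathcal S$ has an integer translate in $\mathcal T=\mathcal S\cap[1,2]^k$.
\end{lemma}

Here scalars are added to every coordinate. Let $\Pi$ be the simplex of probability vectors in $\R^k$, with the pseudometric $\|\pi-\pi'\|=\max_{\tau\in\mathcal S}|(\pi-\pi')\cdot\tau|$.

\begin{lemma}\label{lem:local}
There is a function $\pi(I)\in\Pi$ of $\mu_I$ with the following property. Let $I$ be admissible with graph $G$, and let $v$ be a uniformly random vertex. Then every subsequential limit of $(\pi(I),(G,v),m_v)$, in the local topology, has the form $(\pi,T,\pi\cdot\mathbf m(T))$ with $\pi$ independent of $T$. Adding a port at $v$ changes $\pi(I)$ by $o(1)$ in probability.
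\end{lemma}

Let $T,T'$ be independent, and put $h_j=(m^j(T)+m^j(T'))_+$. Give their edges independent uniform labels in $[0,1]$, and let $\mathcal F_t$ be generated by the components of the two roots among the edges with label at most $t$. The covariances in Theorem~\ref{thm:main} are
\begin{equation}\label{eq:cov}
\operatorname{Cov}(Z_i,Z_j)=\frac c2\int_0^1\E\bigl[\E[h_i\mid\mathcal F_t]\,\E[h_j\mid\mathcal F_t]\bigr]\,dt .
\end{equation}
Note that $\operatorname{Var}Z_j\ge\frac c2(\E h_j)^2>0$.

\subsection{Selecting a minimiser}
Say that the root of $T$ has \emph{type} $\tau\in\mathcal T$ if it has exactly two children, and their vectors are $\tau-1$ and $-\tau$. This has some probability $p_\tau>0$, and it implies $\mathbf m(T)=\tau$. Let $R=R(n)\to\infty$ sufficiently slowly; in particular, constants depending only on $R$ are $n^{o(1)}$. Fix a rule which, given the ball of radius $R$, guesses the type (or that there is none) with error probability $o(1)$, and which assigns types only to vertices of degree two. We use this rule to define types in finite graphs.

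For $K,K'\ge0$ and $\pi\in\Pi$, let $I_{K,K',\pi}$ be the admissible instance with the following ports, besides the default and base ports.
\begin{itemize}
\item There are \emph{probes}, of density $K/\sqrt n$ on $[-\lambda,1]$.
\item There are \emph{pin sites} $(v,s)$, of intensity $K'/\sqrt n$ per vertex. If $v$ has a type $\tau$, the site produces a \emph{pin}, which is a port of price $-\pi\cdot\tau-s$.
\end{itemize}
We couple these instances so that the probes and sites increase with $K,K'$ and do not depend on $\pi$. On $G\sim\G(n,c/n)$, let
\[
X_{K',\pi}=\frac{F(I_{0,K',\pi})-fn}{\sqrt n},\qquad X=X_{0,\pi}.
\]
The last two ingredients are proved in Section~\ref{sec:fluct}.

\begin{lemma}\label{lem:pinned}
There are random vectors $Y\overset d\to(Z_1,\dots,Z_k)$ such that, for every $\pi\in\Pi$,
\[
\lim_{K'\to\infty}\limsup_{n\to\infty}\E|X_{K',\pi}-\pi\cdot Y|=0 .
\]
\end{lemma}

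\begin{lemma}\label{lem:free}
For every fixed $K'$, we have $\min_{\pi}X_{K',\pi}-X\to0$ in probability.
\end{lemma}

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $\pi\mapsto X_{K',\pi}-\pi\cdot Y$ is convex, being a maximum of affine functions. Let $M$ be its largest absolute value on the vertices and the centroid of $\Pi$. The function is at most $M$ everywhere. For each $\pi$, the centroid can be written as $\frac1k\pi+(1-\frac1k)\pi'$ with $\pi'\in\Pi$, so the function is also at least $-2kM$ everywhere. Hence $|\min_\pi X_{K',\pi}-\min_jY_j|\le2kM$.

Lemmas~\ref{lem:pinned} and~\ref{lem:free} now give $X-\min_jY_j\to0$ in probability. The base ports change $F$ by at most $n^{1/4+o(1)}$ whp, so the theorem follows from Lemma~\ref{lem:relax}.
\end{proof}

\section{Analysis of the cavity recursion}\label{sec:cavity}

\subsection{Removing a ball}

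\begin{lemma}\label{lem:cavity}
Fix $r\ge0$. Let $I$ be admissible, let $U$ be the ball of radius $r$ about a uniformly random vertex, and let $J=I-U$. With probability $1-O(n^{-1/10})$, the edges meeting $U$ form a tree, there is no random port in $U$, and the neighbours $a_1,\dots,a_\ell$ of $U$ satisfy
\[
\zeta:=\max_{S\subseteq\{a_1,\dots,a_\ell\}}\Bigl|V_J(S)-\sum_{a\in S}m_a(J)\Bigr|\le n^{-1/10}.
\]
Moreover, the joint law of $\mu_I$, this tree and the values $m_{a_i}(J)$ is within $O(n^{-1/10})$ of the joint law of $\mu_I$, an independent copy of $T$ cut at depth $r+1$, and independent samples from $\mu_I$. (We use the Prokhorov distance, with $W_1$ on the first coordinate.)
\end{lemma}
\begin{proof}
The claims about the tree and the ports are standard. Let $J'$ be obtained from $J$ by recomputing the ports of all sites in the graph with $U$ deleted. Then $J'=J$ except with probability $O(n^{-1/4})$. Given the tree and the set $U$, the $a_i$ are uniformly random distinct vertices, independent of $J'$.

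Write $V_{J'}(S)$ as a telescoping sum of terms $m_a^{S'}$, and remove the elements of each $S'$ one at a time. Lemma~\ref{lem:probe}, applied to the base ports, shows that the quantity $\zeta'$ defined using $J'$ has conditional expectation
\begin{equation}\label{eq:additive}
O\bigl(2^\ell\ell^2/(\theta_0N)\bigr),
\end{equation}
provided that $|U|+\ell\le N/2$. Since $|U|$ and $\ell$ have bounded exponential moments of all orders, Markov's inequality gives the bound on $\zeta$.

Now include one more uniformly random vertex $a$ among the $a_i$. Additivity on this larger set gives $\E|m_a(I)-m_a(J')|=O(n^{-1/5})$, so $\E W_1(\mu_I,\mu_{J'})=O(n^{-1/5})$. The same argument applies to deleting a prescribed vertex. Thus the law of $\mu_{J'}$, which depends on the tree only through $|U|$, can be coupled to that of $\mu_I$ with expected error $O(|U|n^{-1/5})$. This proves the last claim.
\end{proof}

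\subsection{Fixed points and tails}
For a law $\mu$ on $[-\infty,\infty]$, put $Q(s)=c\mu((s,\infty])$. We have $\phi(x)>s$ exactly when $x_{(1)}>s-1$ and $x_{(2)}<-s$. So if $\mu$ is fixed by the recursion, then for all but countably many $s\ge-1/2$,
\begin{equation}\label{eq:Q}
Q(s+1)=cQ(s)e^{-Q(-s-1)},\qquad Q(-s)=\psi(Q(s))-ce^{-Q(-s-1)} .
\end{equation}
Let $a$ and $b$ be the limits of $Q$ at $+\infty$ and $-\infty$. Then $a=cae^{-b}$ and $b=\psi(a)-ce^{-b}$, so $(a,b)$ is $(0,0)$, $(\log c,\log c)$ or $(0,\beta)$. The first case is $\delta_{-\infty}$. The second is a law $\mu_\infty$ supported on $\{\pm\infty\}$. The third case consists of the solutions.

For a solution, $\mu(\{-\infty\})$ is therefore the probability that $T$ is finite. The real part of a solution has exponential tails. Indeed, \eqref{eq:Q} gives $Q(s+1)=(c_*+o(1))Q(s)$ and $\beta-Q(-s)\le cQ(s)^2+(c_*+o(1))(\beta-Q(-s))$ as $s\to\infty$.

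\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Let $A(t)=\int(x-t)_+\,d\mu_I(x)$. Let $A'(t)$ be the same quantity after one step of the recursion, with two entries $-\lambda$ added to the list. For $|t|\le\lambda$, the difference $A(t)-A'(t)$ is a $W_1$-Lipschitz function of $\mu_I$ of size $O(\lambda)$. By Lemma~\ref{lem:cavity},
\[
\E(A(t)-A'(t))^2=\E\bigl[(A(t)-A'(t))((m_v-t)_+-A'(t))\bigr]\le n^{-\Omega(1)}.
\]
So with probability $1-n^{-\Omega(1)}$ we have $|A(t)-A'(t)|\le n^{-\Omega(1)}$ for all $t\in\lambda^{-1}\Z\cap[-\lambda,\lambda]$.

We claim that, with probability $1-n^{-\Omega(1)}$, the law $\mu_I$ also avoids fixed neighbourhoods of $\delta_{-\infty}$ and $\mu_\infty$. Let $\Phi=\Phi(\mu_I)\in[0,1]$ be a Lipschitz cutoff which equals $1$ near one of these two laws and is supported in a small neighbourhood of it. Let $H$ be an optimal configuration.

First consider $\delta_{-\infty}$. By \cite{AKS} and the Efron--Stein bound $\operatorname{Var}F_0=O(\lambda^2N)$, with probability $1-n^{-\Omega(1)}$ the configuration $H$ covers at least $\eta N$ vertices, for a constant $\eta>0$. Thus $\E[\Phi;\,v\text{ covered}]\ge\eta\E\Phi-n^{-\Omega(1)}$. On the good event of Lemma~\ref{lem:cavity} with $r=0$, a covered vertex has a neighbour with $m_a(J)\ge-1$. So the same expectation is at most $(\eta/2)\E\Phi+n^{-\Omega(1)}$, and hence $\E\Phi\le n^{-\Omega(1)}$.

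Next consider $\mu_\infty$. Call a directed edge $u\to v$ \emph{positive} if $m_u(I-uv)>0$. Let $\xi_v\in[-2,2]$ be the number of positive edges of $H$ entering $v$ minus the number leaving $v$, so that $\sum_v\xi_v=0$. Suppose that the good event of Lemma~\ref{lem:cavity} holds and all $|m_{a_i}(J)|\ge10$. Then $v\to u$ is positive exactly when precisely one of the other edges entering $v$ is positive. If $i$ positive edges enter $v$, it follows that $\xi_v\ge0$ for $i\le2$ and $\xi_v=2$ for $i\ge3$. The case $i\ge3$ has probability bounded away from zero. So if the support of $\Phi$ is small enough, then $0=\E[\Phi\xi_v]\ge\Omega(\E\Phi)-n^{-\Omega(1)}$. This proves the claim.

Every weak limit of laws with all the above properties is a solution. By compactness, there are constants $t_0\ge1$ and $\eta>0$ such that all these laws satisfy $ce^{-Q(-t_0)}\le1-\eta$ for large $n$. For integers $t\ge t_0$, the calculation behind \eqref{eq:Q} gives
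\[
A(t)\le A'(t)+n^{-\Omega(1)}\le(1-\eta)A(t-1)+n^{-\Omega(1)}.
\]
Since $A(t-1)\le A(t)+1$, we get $A(t_0)=O(1)$, and iterating proves the lemma.
\end{proof}

\subsection{Vertex and edge increments}
Write $\Delta_v=F(I)-F(I-v)$ and $\Delta_e=F(I)-F(I-e)$. For vertices $a,b$ of an instance $J$, let
\[
d_J(a,b)=|(m_a+1)_+-(m_a^b+1)_+|+|(m_b+1)_+-(m_b^a+1)_+| .
\]
For $e=ab$ put $\err_e=d_{I-e}(a,b)$. Let $\err_v$ be the sum of $d_{I-v}(a,b)$ over pairs of neighbours of $v$.

\begin{lemma}\label{lem:euler}
Every instance satisfies $|\sum_v\Delta_v-\sum_e\Delta_e-F|\le5\sum_v\err_v+\sum_e\err_e$.
\end{lemma}
\begin{proof}
We first note two inequalities, valid in any instance:
\begin{equation}\label{eq:detect}
|V(ab)-m_a-m_b|\le d(a,b)\ \text{ if }V(ab)\ge-1,\qquad m_a+m_b-\max(V(ab),-1)\le2d(a,b).
\end{equation}
Put $\iota=V(ab)-m_a-m_b$, so that $m_a^b=m_a+\iota$ and $m_b^a=m_b+\iota$. For the first inequality, note that for each $t$ between $0$ and $\iota$, one of $m_a+1+t$ and $m_b+1+\iota-t$ is positive. For the second, if the left side is $y>0$, then $\iota\le-y$ and $\max(m_a,m_b)+1\ge y/2$.

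Fix an optimal $H$. Edges outside $H$ and uncovered vertices have increment zero. For $e=uv\in H$ let $x_{u\to v}=F(I)-F(I-e;v)$. Then
\[
|\Delta_e-x_{u\to v}-x_{v\to u}|=|V_{I-e}(uv)-V_{I-e}(u)-V_{I-e}(v)|\le\err_e .
\]

Now let $v$ be covered by items $1$ and $2$. Write $V=V_{I-v}$, identify each edge at $v$ with its other endpoint, and let a port at $v$ contribute its price additively to $V$. Then $\Delta_v=1+V(12)$, and $V(12)=\max_{i\ne j}V(ij)\ge-1$. For $i=1,2$, let $x_i$ be the price if item $i$ is a port, and $x_{u\to v}$ if it is an edge $uv$. In the latter case $x_i=V(12)-\max_{j\ne i}V(j)$. By \eqref{eq:detect} we have $|x_i-V(i)|\le2\err_v$, and so $|\Delta_v-1-x_1-x_2|\le5\err_v$. On summing over vertices and subtracting the sum over edges, the terms $x_{u\to v}$ cancel, leaving the value of $H$.
\end{proof}

The proof of Lemma~\ref{lem:tail} shows that every subsequential limit $\mu$ of $\mu_I$ is almost surely a solution. By Lemma~\ref{lem:cavity}, the errors in Lemma~\ref{lem:euler} have expectation $o(N)$. Using Lemma~\ref{lem:tail} for uniform integrability, we obtain along this subsequence
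\begin{equation}\label{eq:lower}
\E F/N\to\E B(\mu)\ge f .
\end{equation}

\subsection{Upper bounds by duality}\label{sec:dual}
For a solution $\mu$, Kolmogorov's theorem gives an \emph{invariant process}: an assignment of values to the vertices of $T$ which obeys the recursion, and whose values at each depth are independent samples from $\mu$, given the tree up to that depth. Its root value is $-\infty$ exactly when $T$ is finite. Take any solutions $\mu_1,\dots,\mu_k$, and take their invariant processes to be conditionally independent given $T$. Define the \emph{state} of $T$ to be the vector of root values if $T$ is infinite, and the height of $T$ otherwise. The state is a function of the states of the children, which are independent and have the same law.

In an admissible instance, give each directed edge an independent state with this law. At each time step, compute the state of $v\to u$ from the states of the other edges entering $v$. Fix $\lambda'\le\lambda$ and raise the default prices to $-\lambda'$, which can only increase $F$. Let $x^{j,t}_{u\to v}$ be the $j$th entry of the state at time $t$, or $1+h-\lambda'$ if this state is a height $h$; in both cases truncate to $[-\lambda',\lambda']$. For a probability vector $\pi$, define lists indexed by the neighbours $u$ of $v$:
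\[
w_v^{j,t}=\Bigl(\tfrac12\bigl(x^{j,t}_{u\to v}-x^{j,t+1}_{v\to u}\bigr)\Bigr)_u,\qquad w_v^t=\sum_j\pi_jw_v^{j,t}.
\]
If the two ends of each edge are given opposite prices, then $F$ is at most the sum over $v$ of $D$ applied to all the prices at $v$. The average of $w^t$ over $t<r$ is antisymmetric up to $O(\lambda'/r)$. As $D$ is convex and Lipschitz,
\begin{equation}\label{eq:dual}
\E F/N\le\frac1r\sum_{t<r}\E D(w_v^t,\text{ prices of the ports at }v)+O(\lambda'/r).
\end{equation}

To evaluate this, consider reals $x_1\ge x_2\ge x_3\ge\cdots$. Let $z_i$ be $\phi$ of the list with $x_i$ removed, and let $w_i=(x_i-z_i)/2$. Then
\begin{equation}\label{eq:identity}
D(w)=D(x)-\tfrac12\sum_i(x_i+z_i)_+ .
\end{equation}
Indeed, if $1+x_1+x_2\le0$, then $z_1=1+x_2$ and $z_i=1+x_1$ for $i\ge2$, and both sides vanish. Otherwise $z_1=\min(1+x_2,-x_3)$, $z_2=\min(1+x_1,-x_3)$ and $z_i=-x_2$ for $i\ge3$. In that case $w_1,w_2\ge(x_2+x_3)/2\ge w_i$ for $i\ge3$, and both sides equal $1+w_1+w_2$.

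Suppose that all entries and heights entering $v$ have absolute value at most $\lambda'/10$. Then the numbers $x^{j,t+1}_{v\to u}$ are the $z_i$ of the incoming list, extended by two entries $-\lambda'$. For those two entries $w_i\ge x_i$, so using their true prices only lowers $D$. If $r=o(\log N)$, the ball of radius $r+1$ about $v$ agrees with $T$ except with probability $N^{-\Omega(1)}$. Hence
\begin{equation}\label{eq:dualvalue}
\E D(w_v^{j,t},-\lambda',-\lambda')\le B(\mu_j)+O\bigl(e^{-\Omega(\lambda')}+\lambda'N^{-\Omega(1)}\bigr).
\end{equation}

The random ports contribute $o(1)$ to \eqref{eq:dual}. Letting $n$, $r$ and $\lambda'$ tend to infinity in this order gives $\E F/N\le f+o(1)$. Together with \eqref{eq:lower}, this proves that
\begin{equation}\label{eq:LLN}
\E F/N\to f,\quad\text{and every subsequential limit of $\mu_I$ is almost surely a minimiser.}
\end{equation}

\subsection{The structure of minimisers}

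\begin{proof}[Proof of Lemmas~\ref{lem:structure} and~\ref{lem:local}]
Couple finitely many minimisers as above, and let $\mathcal S$ be the support of the real states. A root with one child of state $\tau$ has state $\tau+1$. A root with two children of state $\tau\ge0$ has state $-\tau$. Composing these operations shows that $\mathcal S$ is invariant under negation and integer translation.

For two minimisers, we claim that there are no $(a,a'),(b,b')\in\mathcal S$ with $a>b$ and $a'<b'$. By translation we may assume that all four numbers are positive. Consider a vertex with six incoming states, three of each kind. Then $D(w^1)=1+2a$ and $D(w^2)=1+2b'$. On the other hand, every entry of $w^1+w^2$ is $a+(a'+b')/2$ or $(a+b)/2+b'$, and both are less than $a+b'$. So for $\pi=(\frac12,\frac12)$ the convexity inequality for $D$ is strict here. By continuity, it is strict by a fixed amount on an event whose probability is bounded below. Then \eqref{eq:dual} and \eqref{eq:dualvalue} give $\limsup\E F/N<f$, contradicting \eqref{eq:LLN}.

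Thus $\mathcal S$ is totally ordered. Applying this to two copies of one minimiser shows that the copies agree almost surely, so its invariant process is a function $m(T)$. Comparing $\tau$ with $i-\tau$ for $i\in\Z$ shows that all entries of any $\tau\in\mathcal S$ lie in a common interval $[i/2,(i+1)/2]$.

For $0<t<1$ let $\rho_t(x)=\frac12(\lfloor x+t\rfloor+\lceil x-t\rceil)$. This map is odd and nondecreasing, and it commutes with integer translations. So $\rho_t(m(T))$ is the invariant process of a solution $\rho_t\mu$. Moreover $\int_0^1\rho_t(x)\,dt=x$, and $\rho_t$ weakly preserves the signs of $x+y$ and $1+x+y$. Hence $B(\mu)=\int_0^1B(\rho_t\mu)\,dt$, and $\rho_t\mu$ is a half-integral minimiser for almost every $t$. We show in Section~\ref{sec:finite} that there are only finitely many of these, which completes the proof of Lemma~\ref{lem:structure}. It also follows that the invariant process of every minimiser is $\pi\cdot\mathbf m(T)$ for some $\pi\in\Pi$.

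The law of $\pi\cdot\mathbf m(T)$ determines $\pi$ up to distance zero, since $\tau\mapsto\pi\cdot\tau$ is monotone on $\mathcal S$. Choose $\pi(I)$ to make this law as close as possible to $\mu_I$. By Lemma~\ref{lem:cavity} for each $r$, and by \eqref{eq:LLN}, the limit of $((G,v),m_v)$ given the limit of $\mu_I$ is the invariant process of that minimiser. Finally, adding a port at $v$ moves each $m_a$ with $a\ne v$ by at most $|m_a^v-m_a|$, so it moves $\mu_I$ by $o(1)$ in probability, by Lemma~\ref{lem:probe}. This proves Lemma~\ref{lem:local}.
\end{proof}

\section{Counting half-integral minimisers}\label{sec:half}

By \eqref{eq:Q}, the point $(Q(s),Q(-s))$ is the image of $(Q(s+1),Q(-s-1))$ under the area-preserving map
\[
\Theta(a,b)=\bigl(ae^b/c,\ \psi(ae^b/c)-ce^{-b}\bigr).
\]
It has a saddle at $(0,\beta)$, with derivative $\operatorname{diag}(1/c_*,c_*)$. The unstable manifold has the usual Poincar\'e parametrisation: an analytic immersion $\Gamma=(\Gamma_1,\Gamma_2)\colon\R\to\R^2$ with $\Gamma(0)=(0,\beta)$, $\Gamma'(0)=(1,0)$ and $\Theta(\Gamma(c_*z))=\Gamma(z)$.

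For a half-integral minimiser put $q=Q(1/4)$ and $p=Q(-1/4)$. Then
\[
(q,p)=\Gamma(z),\qquad(p,q)=\Gamma(z'),\qquad0<z\le z'\le z/c_*,
\]
where $z$ and $z'$ are the limits of $c_*^{-i}Q(i+1/4)$ and $c_*^{-i}Q(i-1/4)$ over integers $i\to\infty$. The pair $(q,p)$ determines the minimiser.

Two distinct half-integral minimisers can be ordered so that their joint support contains $(0,1/2)$. It then contains $(i,i\pm1/2)$, but not $(i\pm1/2,i)$, for every integer $i$. So they are \emph{nested}:
\[
q<\tilde q\le\tilde p<p,\qquad z<\tilde z\le\tilde z'<z'.
\]

\subsection{Finiteness}\label{sec:finite}
Let $E$ be the set of $(z,z')$ such that $\Gamma(z')=(\Gamma_2(z),\Gamma_1(z))$. Two analytic arcs either meet at isolated points or locally coincide. So the non-isolated points of $E$ form a closed set which is locally the graph of an analytic diffeomorphism.

Suppose that there are infinitely many half-integral minimisers. By nestedness they have an accumulation point, and the component through that point is the graph of a decreasing function $z'=\iota(z)$. Follow this graph in the direction of decreasing $z$. Being closed and without endpoints, it must reach the line $z'=z/c_*$. Thus $\kappa=c_*\iota$ has a fixed point $z_0$ with $\kappa'(z_0)<0$, and near $z_0$ we have
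\[
\Gamma_1(\kappa z)=c\Gamma_2(z)e^{-\Gamma_2(\kappa z)},\qquad\Gamma_1(z)=\psi(\Gamma_2(z))-ce^{-\Gamma_2(\kappa z)}.
\]
Since $\Gamma$ is an immersion, the second equation shows that $\Gamma_2'(z_0)\ne0$. So both $\Gamma_2$ and $w(z)=\Gamma_2(\kappa z)-\Gamma_2(z)$ are local coordinates.

Comparing the first equation at $z$ with the second at $\kappa z$ gives $w(\kappa z)=-\log(1+w(z))$. Hence $w(\kappa^2z)-w(z)=O(w^3)$, whereas $\Gamma_2(\kappa^2z)-\Gamma_2(z)=w-\log(1+w)\sim w^2/2$. These estimates for the displacement of $\kappa^2$ contradict each other.

\subsection{Uniqueness}
Recall the Schwarzian derivative $Sg=g'''/g'-\frac32(g''/g')^2$.

\begin{lemma}\label{lem:schwarz}
Suppose that the points $(q,p)$ and $(p,q)$ of all half-integral minimisers lie on an arc of $\Gamma$ which is the graph of a function $g$, with $g'<0$ and $Sg\ne0$ throughout. Then $k=1$.
\end{lemma}
\begin{proof}
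Take two nested minimisers. On $[q,p]$, the map $g\circ g$ has nonvanishing Schwarzian derivative. It therefore changes every cross-ratio, and has at most three fixed points. So $\tilde q=\tilde p$, and $g-g^{-1}$ has no zero in $(q,\tilde q)$.

For a point $(a_0,b_0)$ on the arc, let $(a_i,b_i)=\Theta^{-i}(a_0,b_0)$ and
\[
\mathcal A(a_0)=\sum_{i\ge0}\Bigl(\int_0^{a_i}\psi-ca_ie^{-b_{i+1}}-a_{i+1}b_{i+1}\Bigr).
\]
By \eqref{eq:Q}, the partial derivatives in $a_i$ and $b_i$ vanish for $i\ge1$, and $\mathcal A'=g$. Since $D(x)$ is the length of $\{s:-x_{(2)}<s<1+x_{(1)}\}$, we have
\[
cB(\mu)=\int_{-1/2}^\infty\Bigl(\int_0^{Q(s)}\psi-cQ(s)e^{-Q(-s-1)}\Bigr)ds-\int_0^\infty Q(s)Q(-s)\,ds=\tfrac12\bigl(\mathcal A(q)+\mathcal A(p)-pq\bigr).
\]
Hence $2c(B(\mu)-B(\tilde\mu))=\int_q^{\tilde q}(g^{-1}-g)\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT} for $c$ close to $1$]
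Let $c=1+\eps$ and rescale by $(a,b)=\eps(x,y)$. Then $\Theta=\mathrm{id}+\eps\mathbf v+O(\eps^2)$, locally uniformly on $\mathbb C^2$, where
\[
\mathbf v(x,y)=\bigl(x(y-1),\ y-y^2/2-x^2/2\bigr).
\]
The unstable manifold of $\mathbf v$ at $(0,2)$ follows the ellipse $x^2/3+(y-1)^2=1$, and first crosses the diagonal at $(3/2,3/2)$.

The rescaled map $\Gamma$ converges to the parametrisation of this manifold. Indeed, its Taylor coefficients of order $i\ge2$ are computed recursively from nonlinear terms of size $O(\eps)$, divided by $c_*^{-i}-c_*^{\pm1}\ge\eps/2$. The method of majorants gives convergence on a fixed disc. A further $O(1/\eps)$ applications of $\Theta$, which approximate the flow of $\mathbf v$, extend this to a complex neighbourhood of any bounded real interval. In particular, all derivatives converge.

For a minimiser, all the points $\Gamma(c_*^iz)$ with $i\ge0$ satisfy $x\le y$, while $\Gamma(z')$ satisfies $x\ge y$. Since $c_*\to1$ and $z\le z'\le z/c_*$, both $z$ and $z'$ converge to the parameter of the first crossing. The function $1+\sqrt{1-x^2/3}$ has derivative $-1$ and Schwarzian derivative $16/3$ at $x=3/2$. So Lemma~\ref{lem:schwarz} applies.
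\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT} for $c\ge6$]
Let $\varrho=ce^{-c}<0.015$. The numerical bounds below are worst at $c=6$. Start from $(a_0,b_0)=(q,p)$ or $(p,q)$, let $(a_i,b_i)=\Theta^{-i}(a_0,b_0)$, and put $r_i=ce^{-b_i}=a_i/a_{i-1}$ for $i\ge1$. Then
\begin{equation}\label{eq:ri}
b_0=\psi(a_0)-r_1,\qquad r_i=c\exp\bigl(r_{i+1}-\psi(a_0r_1\cdots r_i)\bigr).
\end{equation}

We first show that $r_i\le1.25\varrho$ for all $i\ge1$. This holds for large $i$, since $r_i\to c_*=\varrho e^{c_*}\le\varrho e^{e\varrho}$. Suppose it holds for $i+1$, and write $(a,b)=(a_i,b_i)$. Monotonicity of $Q$ gives $a\le a_{i-1}\le b$, so $a\le cbe^{-b}$. Also $b+0.02\ge c(1+a)e^{-a}$. Therefore
\[
a(1+a)e^{-a}\le b(b+0.02)e^{-b}\le0.55 .
\]
The first inequality excludes $a\ge2$, because $b\ge a$ and the middle expression is decreasing for $b\ge2$. The bound $0.55$ excludes $0.7\le a\le2$. So $a<0.7$ and $b\ge0.84c$. This in turn gives $a\le0.84c^2e^{-0.84c}$, and then $b\ge c-ca^2/2-0.02\ge c-0.14$. Thus $r_i\le1.25\varrho$.

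Now let $a_0$ be complex with $|a_0|\le c+2$, and consider complex sequences with $|r_i|\le1.25\varrho$. Then $|a_0r_1\cdots r_i|\le0.149$ and $|\psi(a_0r_1\cdots r_i)-c|\le0.075$. So the right side of the recursion in \eqref{eq:ri} lies within $0.1\varrho$ of $\varrho$, and it is $\frac15$-Lipschitz in the supremum norm. Its unique fixed point gives an analytic function $r_1=r(a_0)$. By Cauchy's estimates, $|r'|,|r''|,|r'''|\le0.075\varrho$ on $[0,c]$.

All the relevant points thus lie on the graph of $g=\psi-r$, which is an arc of $\Gamma$. They lie over $[3\varrho,c]$, because $q\ge Q(3/4)\ge p\varrho$, and $p>3$ if $q\le1$. On this interval $|\psi'(a)|=cae^{-a}\ge6\varrho$, so the three derivatives of $r$ are at most $|\psi'|/80$. With $y=1/a-1$ we have $\psi''/\psi'=y$ and $\psi'''/\psi'=-1-2y$. Hence $g'<0$ and
\[
(g'/\psi')^2Sg\le-\bigl(1+2y+\tfrac32y^2\bigr)+\frac{3+5|y|}{80}\le-\frac{1+y^2}5+\frac{3+5|y|}{80}<0 .
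\]
Again Lemma~\ref{lem:schwarz} applies.
\end{proof}

\section{Estimating fluctuations}\label{sec:fluct}

\subsection{Changing the number of vertices}
Fix $\pi$. For $\nu\ge n$, consider $I_{K,K',\pi}$ on the graph $\G(N,c/\nu)$ with $N\sim\operatorname{Poisson}(\nu)$, and define
\[
u_\nu(K,K')=\sqrt n\,(\E F/\nu-f).
\]
Conditional on $N$ this instance is admissible, except with probability $\exp(-\nu^{\Omega(1)})$, which we may ignore. Put $\nu_1=e^{n^2}$. Error terms $o(1)$ below are uniform for bounded $K,K'$, and constants in $O(\cdot)$ do not depend on $K,K'$.

\begin{lemma}\label{lem:scale}
For fixed $K>0$ we have $|u_n(K,K')-u_{\nu_1}(K,K')|\le O(1/K)+o(1)$. Also $u_{\nu_1}(0,K')=o(1)$.
\end{lemma}
\begin{proof}
Let $\Delta_v+\kappa_v$ be the decrease in $F$ when we delete $v$ and then recompute the pins, and define $\kappa_e$ similarly. Differentiating in the Poisson parameter and in the edge probability gives
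\begin{equation}\label{eq:scale}
\nu^2\frac d{d\nu}\frac{\E F}\nu=\E\Bigl[\sum_v(\Delta_v+\kappa_v)-\sum_e(\Delta_e+\kappa_e)-F\Bigr].
\end{equation}
For $e=uv$, let $\kappa_{u\to v}$ be the decrease in $F(I-e)$ when we recompute only the pins within distance $R$ of $u$ in $G-e$. By Lemma~\ref{lem:euler}, the expression in brackets is at most $\sum_v\xi_v$ in absolute value, where
\[
\xi_v=5\err_v+\Bigl|\kappa_v-\sum_{u\sim v}\kappa_{u\to v}\Bigr|+\sum_{u\sim v}\bigl(\err_{uv}+|\kappa_{uv}-\kappa_{u\to v}-\kappa_{v\to u}|\bigr).
\]
Note that $\xi_v=0$ for an instance on a tree, since $F$ is additive over components.

Suppose first that there is no pin site within distance $R+1$ of $v$. Then the terms $\kappa$ vanish, and the terms $\err$ can be evaluated with the pins recomputed. The recomputed instance on $G-v$ is independent of the neighbours of $v$, and the one on $G-uv$ is independent of whether $uv$ is an edge. Lemma~\ref{lem:probe}, applied to the probes, bounds the total expected contribution of these vertices by $O(\sqrt n/K)$.

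Suppose instead that there is such a site. Look for $r\in\{2R,4R,\dots,12R\}$ such that no pin site has distance in $(r,r+2R]$ from $v$. If there is no such $r$, then six sites lie within distance $14R$; these vertices contribute $\nu n^{-3+o(1)}$ in expectation. If there is such an $r$, the pins outside the ball $U$ of radius $r$ do not change when $U$ is deleted. Vertices for which the edges meeting $U$ do not form a tree contribute $n^{o(1)}$. For the others, replace each edge leaving $U$ by a port of price $m_{a_i}(I-U)$. Comparison with this tree instance gives $\xi_v=O(\deg(v)^2\zeta')$. By \eqref{eq:additive}, and since a nearby site has probability $n^{-1/2+o(1)}$, the total expected contribution is $n^{-1/2+o(1)}/\theta_0$.

The right side of \eqref{eq:scale} is thus at most $O(\sqrt n/K)+n^{1/4+o(1)}+\nu n^{-3+o(1)}$ in absolute value. Integrating from $n$ to $\nu_1$ proves the first claim.

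When $K=K'=0$, the same argument with the base ports bounds the right side by $O(1/\theta_0)$. For fixed $n$ we have $\liminf_{\nu\to\infty}\E F/\nu\ge f$, by \eqref{eq:LLN} and because $F_0$ is nonincreasing in $\lambda$. Integrating from $\nu_1$ to infinity gives $u_{\nu_1}(0,K')\ge u_{\nu_1}(0,0)\ge-o(1)$.

For the upper bound, discard the pins at vertices where one of the two branches does not reach distance $\lfloor\sqrt{\log n}\rfloor$. These are a proportion $o(1)$ of the pins, and all intermediate instances are admissible. So by Lemma~\ref{lem:tail} this changes $u_{\nu_1}$ by $o(1)$. Now apply \eqref{eq:dual} and \eqref{eq:dualvalue} to $\mu_1,\dots,\mu_k$ and $\pi$, with $r=n$ and $\lambda'=\lambda$. The error terms and the base ports contribute $o(n^{-1/2})$.

If a vertex of type $\tau$ receives the states $\tau-1$ and $-\tau$, then $w_v^t=(\pi\cdot\tau-1,-\pi\cdot\tau)$, and its pins do not increase $D$. For $t\ge\sqrt{\log n}$, a typed vertex receives these states with probability $1-o(1)$. If it receives other real states, the increase is bounded by their size, which has exponential tails. If it retains its pins but receives a height, the increase is $O(\lambda)$; this event has probability $e^{-\Omega(\sqrt{\log n})}$. Times $t<\sqrt{\log n}$ are negligible. So the pins also contribute $o(n^{-1/2})$.
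\end{proof}

\subsection{Gaussian approximation}

\begin{proof}[Proof of Lemma~\ref{lem:pinned}]
Generate $G\sim\G(n,c/n)$ by giving each pair $e$ a Poisson process on $[0,1]$ of rate $-\log(1-c/n)$. Let $M_e$ be the compensated process, and let $(\mathcal G_t)$ be the filtration. Choose bounded approximations $h_j^R$ to $h_j$ which depend on the balls of radius $R$ about the two roots and converge in $L^2$. For a pair $e$, evaluate $h_j^R(e)$ on the balls about its endpoints, and put
\[
Y_j=\frac1{\sqrt n}\sum_e\int_0^1\E[h_j^R(e)\mid\mathcal G_{t-}]\,dM_e(t).
\]
For fixed $R$, the jumps are $O(n^{-1/2})$. By the law of large numbers for neighbourhood counts, the predictable covariations converge in probability to \eqref{eq:cov} with $h^R$ in place of $h$. So the martingale central limit theorem gives $Y\overset d\to Z$ when $R\to\infty$ slowly.

Write $\eta=\|\pi(I)-\pi\|$. Since $\mathcal S$ is totally ordered and symmetric, $(\pi\cdot\mathbf m(T)+\pi\cdot\mathbf m(T'))_+=\sum_j\pi_jh_j$. By Lemmas~\ref{lem:probe}, \ref{lem:tail} and~\ref{lem:local}, the effect on $F$ of adding a random edge $e$ differs from $\sum_j\pi_jh_j^R(e)$ by $O(\E\eta^2)+o(1)$ in mean square. (The new edge alters a pin with probability only $n^{-1/2+o(1)}$.) Also $\operatorname{Var}(F\mid G)\le n^{1/2+o(1)}$, by the Poincar\'e inequality for the ports.

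The Clark--Ocone formula~\cite{LP} writes $\E[F\mid G]-\E F$ as the sum over $e$ of the integral, against $M_e$, of the conditional expected effect of adding $e$. Therefore
\begin{equation}\label{eq:ES}
\E(X_{K',\pi}-\E X_{K',\pi}-\pi\cdot Y)^2=O(\E\eta^2)+o(1).
\end{equation}

It remains to control $\eta$ and the mean. Let $u_*$ be defined like $u_n$, but with $N=n$, so that $\E X_{K',\pi}=u_*(0,K')$. For each $u\in\{u_*,u_n,u_{\nu_1}\}$, Lemmas~\ref{lem:tail} and~\ref{lem:local} give
\begin{align}
\partial_Ku&=\tfrac12\E(1+\pi\cdot\mathbf m(T))_+^2+O(\E\eta)+o(1),\label{eq:dK}\\
\partial_{K'}u&=\tfrac12\E\sum_{\tau\in\mathcal T}p_\tau\bigl((\pi(I)-\pi)\cdot\tau\bigr)_+^2+o(1)\ge\Omega(\E\eta^2)-o(1).\label{eq:dK'}
\end{align}
The last inequality holds because $\mathcal T$ is invariant under $\tau\mapsto3-\tau$.

Similarly, let $a(i)$ be the expectation of $F$ on $\G(i,c/n)$. For $|i-n|\le n^{2/3}$, the difference $a(i+1)-a(i)$ equals a constant depending only on $\pi$, plus $O(\E[\eta\mid N=i])+o(1)$. For $N\sim\operatorname{Poisson}(n)$, the tail probability beyond $i$, in the direction away from $n$, is $O(\sqrt n\Pr[N=i])$. Summing by parts, and using $\E N=n$, gives
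\begin{equation}\label{eq:depois}
|u_*-u_n|=O(\E\eta)+o(1),
\end{equation}
where $\eta$ refers to the model of $u_n$.

Let $A$ be large and put $K_1=A^{1/4}$. By Lemma~\ref{lem:scale}, \eqref{eq:dK} and \eqref{eq:depois}, all three functions $u$ are $O(K_1)$ for $K\le K_1$ and $K'\le2A$. Integrating \eqref{eq:dK'}, we find $K'\in[A,2A]$ such that $\E\eta^2=O(K_1/A)+o(1)$ in all three models, both at $K=0$ and on average over $K\in[0,K_1]$. Apply Lemma~\ref{lem:scale} at $K=K_1$, and integrate \eqref{eq:dK} back to $K=0$ for both $u_n$ and $u_{\nu_1}$. With \eqref{eq:depois}, this yields
\[
|u_*(0,K')|=O\bigl(1/K_1+K_1\sqrt{K_1/A}\bigr)+o(1)=O(A^{-1/8})+o(1).
\]
By \eqref{eq:ES}, the same bound holds for $\E|X_{K',\pi}-\pi\cdot Y|$. Finally, $X_{K',\pi}$ is nondecreasing in $K'$. So $X_{A,\pi}$ lies between the two variables that this argument provides for $A/2$ and for $A$, and the lemma follows.
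\end{proof}

\subsection{Choosing the pins to fit the graph}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Clearly $X_{K',\pi}\ge X$. Fix a small $K>0$, a much smaller $\kappa>0$, and $\pi\in\Pi$. Write $I_t=I_{K,t,\pi}$. In this proof, error terms $o(\cdot)$ hold in probability.

A probe of price $s$ at $a$ is used exactly when $s+m_a>0$ in the instance without that probe. By the Mecke formula and Lemma~\ref{lem:local}, the number of used probes in $I_t$ with price in $[-3,0]$ at vertices of type $\tau$ is therefore
\[
K\sqrt n\,\bigl(p_\tau\,\pi(I_t)\cdot\tau+o(1)\bigr).
\]
By Lemma~\ref{lem:probe}, each pin changes this number by at most one. So $\|\pi(I_t)-\pi(I_0)\|\le O(\kappa/K)+o(1)$ for each $t\le\kappa$.

The process $F(I_t)$ differs from its compensator by $n^{1/4+o(1)}$. As in \eqref{eq:dK'}, the compensator grows at rate at most $\sqrt n\,\|\pi(I_t)-\pi\|^2$, up to an error of mean $o(\sqrt n)$. Hence
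\begin{equation}\label{eq:cubic}
F(I_\kappa)-F(I_0)\le\kappa\sqrt n\,\bigl(\|\pi(I_0)-\pi\|+O(\kappa/K)\bigr)^2+o(\sqrt n).
\end{equation}

Next consider the trails between optimal configurations of $I_0$ and $I_{K'}$. A trail which improves the former contains one or two pins, and gains $O(\lambda)$. We obtain $I_\kappa$ from $I_{K'}$ by keeping each pin independently with probability $\kappa/K'$. Toggle all improving trails whose pins are kept. By Chebyshev's inequality,
\begin{equation}\label{eq:quadratic}
F(I_\kappa)-F(I_0)\ge(\kappa/K')^2\bigl(F(I_{K'})-F(I_0)\bigr)-o(\sqrt n).
\end{equation}

Both \eqref{eq:cubic} and \eqref{eq:quadratic} hold simultaneously for all $\pi$ in a finite $\kappa$-net of $\Pi$. For the point of the net closest to $\pi(I_0)$, they give $F(I_{K'})-F(I_0)\le O_{K,K'}(\kappa\sqrt n)$ whp. Moreover $F(I_{0,K',\pi})\le F(I_{K'})$, and the expected contribution of the probes to $F(I_0)$ is $O(K\sqrt n)$ by \eqref{eq:dK}. Let $\kappa\to0$ and then $K\to0$.
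\end{proof}

\section{Reduction to a single cycle}\label{sec:cycle}

In this section $G\sim\G(n,c/n)$, and we prove Lemma~\ref{lem:relax}.

\subsection{There are few cycles}

\begin{lemma}\label{lem:few}
There is $\eps>0$ such that whp, for some $d\ge1$, the graph $G$ contains $d$ disjoint paths covering at least $F_0(G)+2\lambda d-n^{1/2-\eps+o(1)}$ vertices.
\end{lemma}
\begin{proof}
Let $j=\lceil\delta_1\log n\rceil$ for a small constant $\delta_1>0$, and let $\eps>0$ be much smaller still. Let $I$ be the admissible instance with extra ports of density $\theta=n^{-1/2+\eps}$ on $[-10j,-j]$. Break ties by giving fixed, infinitesimal, additive weights to all possible edges and default ports. Let $H$ be the optimal configuration.

By Lemma~\ref{lem:tail}, the expected number of extra ports in $H$ is at most $\theta n\E(m_v-j)_+=O(1/\theta)$. We will show that whp $H$ has at most $\theta^{-1}\log n$ cycles. This suffices: delete an edge from each cycle, and note that all but $n^{1/2-\eps+o(1)}$ of the $2d$ ends of the resulting paths are default ports of $H$.

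We use two estimates. First, for fixed $S$, $b$ and $t\in[j,10j-1]$, Lemma~\ref{lem:probe} gives
\begin{equation}\label{eq:cross}
\sum_a\Pr\bigl[(t,t+1)\text{ lies between }m_a^S\text{ and }m_a^{S\cup\{b\}}\bigr]\le1/\theta .
\end{equation}
Second, when $b$ is forced, the path starting at $b$ ends at just one other port. So the Mecke formula gives
\begin{equation}\label{eq:path}
\sum_a\Pr\bigl[m_a^b\ge j+1,\text{ and the optimum forcing $a,b$ has a path from $a$ to $b$}\bigr]\le1/\theta .
\end{equation}
Conditioning on the absence of one or two specified edges increases each probability by a factor of at most $1+o(1)$.

Call an edge $e=ab$ \emph{tame} if $V_{I-e}(a),V_{I-e}(b)\le2j$ and $V_{I-e}(ab)\le4j$. By Lemmas~\ref{lem:probe} and~\ref{lem:tail}, whp all but $o(n)$ edges are tame. For edges on cycles of $H$ we can say more. By \eqref{eq:path}, all but an expected $O(1/\theta)$ of them satisfy $m_a^b,m_b^a<j+1$ in $I-e$. By \eqref{eq:cross}, all but an expected $O(1/\theta)$ of those also satisfy $m_a,m_b<j+2$, and so are tame.

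Let $e=ab$ and $e'=a'b'$ be disjoint tame edges of $H$. Put $V=V_{I-e-e'}$ and $V^*=V(aba'b')$. Optimality and tameness give
\[
V(\emptyset)\le V^*,\qquad\max(V(\emptyset),V(ab))\ge V^*-4j,\qquad V(S)\le V^*+2j
\]
for every $S\subseteq\{a,b,a',b'\}$ of odd size. Call the pair \emph{compatible} if $V(ab'),V(ba')<V^*+10j$. If $V(ab')\ge V^*+10j$, then in $I-e-e'$ we have $m_{b'}^a\ge8j$ and $\min(m_{b'},m_{b'}^{ab})\le6j$. The other case is symmetric. So \eqref{eq:cross} bounds the expected number of incompatible pairs by $O(n^{-2}\cdot n^3/\theta)=O(n/\theta)$.

There is a constant $\eta>0$ such that whp $H$ has at least $4\eta n$ edges (by \cite{AKS}), and $G$ has at least $2\eta n$ isolated vertices without random ports. Work on this event. The preceding estimates show that, apart from an expected $O(1/\theta)$ exceptions, every cycle of $H$ is \emph{good}: it has length at most $\eta n$, and each of its edges has at least $\eta n$ compatible partners outside it.

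Take an edge $e$ on a good cycle of length $\ell$, together with such a partner $e'$. Replace $e$ and $e'$ by paths from $a$ to $b'$ and from $b$ to $a'$, each with $10j$ internal vertices chosen from those isolated vertices. Call the new graph $G'$.

We claim that every optimal configuration of $G'$ uses both new paths in full. By compatibility, this is strictly better than omitting one or both. Using a path from one end only is no better than using it in full, because $|m|\le\lambda$. Moreover, if both paths are used and at least one is used from one end only, the loss is at least $\lambda-2j>0$, by the bound on $V(S)$ for $|S|=3$. Any other use of default ports inside a new path is strictly suboptimal. This proves the claim.

By the tie-breaking rule, the optimum $H'$ of $G'$ therefore consists of $H-e-e'$ and the two new paths. It contains a segment from $a'$ to $b'$ with exactly $\ell+20j+2$ vertices. Given $G'$, the ports and $\ell$, there are at most $2n$ choices for this segment, and it determines the whole operation. There are at least $(\eta n)^{20j}$ choices of internal vertices, and $\Pr[G']/\Pr[G]\ge(c/n)^{20j}$. Writing $C_\ell$ for the number of good cycles of length $\ell$ on our event, we obtain
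\[
\E C_\ell\cdot\ell\cdot\eta n\cdot(\eta c)^{20j}\le2n .
\]
For small $\delta_1$ this gives $\sum_\ell\E C_\ell\le n^{1/4}$. Markov's inequality completes the proof.
\end{proof}

\subsection{Joining paths}
The \emph{kernel} $\mathcal K$ is the multigraph obtained from the 2-core of the giant component by suppressing vertices of degree two. Ding, Lubetzky and Peres~\cite{DLP} proved that the giant component is contiguous to the following model. Take $n$ independent Poisson variables with a common mean $\beta+o(1)$, and form the configuration model on those that are at least $3$ (conditioned to have even sum). Replace its edges by paths of independent geometric lengths, and attach independent $\operatorname{Poisson}(c_*)$ Galton--Watson trees to all vertices.

The other components of $G$ have size $O(\log n)$ whp. So whp every path of $G$ which avoids the kernel vertices has length $O(\log n)$, and $\mathcal K$ has $\Omega(n)$ edges and maximum degree at most $\log n$. Also, whp
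\begin{equation}\label{eq:sparse}
\text{every set of $s\le n/\log^{50}n$ vertices of $\mathcal K$ spans at most $1.05s$ edges.}
\end{equation}
Indeed, in the configuration model the failure probability is at most $\sum_s(en/s)^s(Cs\log^2n/n)^{1.05s}=o(1)$.

\begin{lemma}\label{lem:posa}
Whp the following holds. For every system of $d\ge1$ disjoint paths in $G$ covering at least $n^{2/3}$ vertices, there are at least $n^2/\log^{105}n$ pairs $e$ such that $G+e$ contains a system of at most $d-1$ disjoint paths (or a cycle, if $d=1$) covering at most $O(\log^2n)$ fewer vertices.
\end{lemma}
\begin{proof}
If some path has no kernel vertex, delete it. Otherwise trim each path to its first and last kernel vertices, and view it as a path in $\mathcal K$. Chain these paths into a single path using $d-1$ artificial \emph{links}.

Keeping the first vertex fixed, allow three moves at the last vertex $v$. We may delete $v$. We may append a $\mathcal K$-neighbour of $v$ that is not on the path. Or we may \emph{rotate}, adding a $\mathcal K$-edge from $v$ to a vertex $u$ on the path and removing the edge or link from $u$ to its successor. A trimmed end meets the interior of at most one kernel edge, and each kernel edge meets at most two trimmed ends. So after $O(\log n)$ moves, we can restore all but $O(\log n)$ of the trimmed ends, and have lost only $O(\log^2n)$ vertices of $G$. If such a sequence of moves removes a link, then every pair $e$ works. Assume that this never happens.

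Let $S_i$ be the set of last vertices reachable in at most $i$ moves. Let $U$ be the set of $\mathcal K$-neighbours of $S_i$ outside $S_{i+1}$, and let $M\ge3|S_i|$ be the sum of the degrees in $S_i$. Suppose that $u\in U$ is adjacent to $v\in S_i$. Then $u$ lies on the corresponding path and is not the predecessor of $v$, so its successor is a second neighbour of $u$ in $S_{i+1}$. Hence $S_{i+1}\cup U$ spans at least $M/2+|U|$ edges.

If $|S_{i+1}|\le\frac54|S_i|$, then this set has at most $3M/2$ vertices, and at least $M/12$ more edges than vertices. This contradicts \eqref{eq:sparse} unless $|S_i|\ge n/\log^{52}n$. So we reach that many last vertices in $O(\log n)$ moves. For each of them, repeat the argument at the other end. Adding any of the resulting pairs as an edge closes the path into a cycle with $d-1$ links, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:relax}]
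Take $\eps$ and the $d$ paths from Lemma~\ref{lem:few}; they cover $\Omega(n)$ vertices. Let $s=\lceil n^{1/2-\eps/2}\rceil$. Perform $2s$ rounds of sprinkling, in each of which every pair is added with probability $n^{-2}\log^{106}n$. Call the final graph $G^+$.

The expected number of added edges is $o(\sqrt n)$, so each intermediate graph is within total variation distance $o(1)$ of $\G(n,c/n)$, uniformly. By Lemma~\ref{lem:posa}, each round fails to reduce the number of paths with probability $o(1)$, until a cycle is formed. By Markov's inequality, whp we can make $\min(d,s)$ reductions.

If $d>s$, then attaching default ports to the remaining paths gives
\[
F_0(G^+)\ge F_0(G)+2\lambda s-O(s\log^2n)\ge F_0(G)+\lambda s .
\]
But in the presence of the base ports, a random edge increases $F$ by $O(1)$ in expectation, by Lemmas~\ref{lem:probe} and~\ref{lem:tail}. Hence $\E[F_0(G^+)-F_0(G)]=O(s\log^{106}n)+n^{1/4+o(1)}=o(\lambda s)$.

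So whp $F_0(G^+)<F_0(G)+\lambda s$ and $d\le s$. We then obtain a cycle, and
\[
L(G^+)\ge F_0(G)-O(s\log^2n)\ge F_0(G^+)-2\lambda s .
\]
Since $G^+$ is within total variation distance $o(1)$ of $G$, the lemma follows with $\eps/3$ in place of $\eps$.
\end{proof}

\end{document}
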